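\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Sph}{\mathbb S}
\newcommand{\PP}{\mathbb P}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\Ly}{\mathcal L}
\newcommand{\pa}{\partial}
\newcommand{\Ob}{\overline\Omega}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dive}{div}

\begin{document}
\title{Feedback Stabilization for the Three-Dimensional Euler Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct feedback forces, supported in any open set that meets every boundary component, under which smooth solutions of the three-dimensional incompressible Euler equations are global and return to rest at the optimal rate $1/t$. The proof rests on a weighted energy estimate, valid for data of any size, whose weight comes from an escape function for a non-stationary potential flow.
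\end{abstract}
\maketitle

\section{Introduction}

An ideal incompressible fluid in a container $\Omega$, driven by a body force $f$, obeys the Euler equations
\begin{equation}\label{euler}
\pa_tu+u\cdot\nabla u+\nabla p=f,\qquad \dive u=0,\qquad u\cdot\nu|_{\pa\Omega}=0 .
\end{equation}
Here $u$ is the velocity, $p$ is the pressure, and $\nu$ is the outer normal. We are interested in forces that vanish outside a small set $\omega$ and are computed from the current state of the system.

Pairing \eqref{euler} with $u$ gives
\[
\frac12\frac{d}{dt}\int_\Omega|u|^2\,dx=\int_\Omega f\cdot u\,dx,
\]
so a localized friction $f=-a(x)u$ with $a\ge0$ makes the kinetic energy nonincreasing. This does not bring the fluid to rest: a compactly supported steady flow \cite{Gav} placed away from the support of $a$ never feels the friction. Nor does the energy control the derivatives on which the life span of a solution depends.

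The stabilization problem asks for a feedback law under which every smooth solution is global, small solutions remain small, and all solutions tend to zero. In two dimensions it was solved by Coron \cite{Cor99} for simply connected domains, and by Glass \cite{Gla05} for multiply connected ones. Both use a boundary control on a set that meets each boundary component. See \cite{Cor07,Gla12} for accounts of this subject, and \cite{Ner} for a related problem in a strip. For viscous fluids there is a large theory of local stabilization, see for instance \cite{BRS,CGPP}, but it depends on parabolic smoothing.

For the three-dimensional Euler equations, Glass \cite{Gla00} proved exact controllability, extending the planar result of Coron \cite{Cor96}. Those controls are prescribed in advance for each initial state. To our knowledge the feedback problem has remained open. Two ingredients of the planar argument are missing. First, the vorticity no longer satisfies a maximum principle, and solutions are not known to be global. Second, the planar laws use a steady potential flow without stagnation points to carry the vorticity to the control region. The flows that do this in \cite{Gla00} depend on time.

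We overcome both difficulties with an idea from the recent work of Arsenault and Tohaneanu \cite{AT} on damped waves with non-stationary coefficients. Suppose that every trajectory of a time-dependent flow collects a fixed amount of damping in time $L$. They average the damping along the flow against the kernel $L-r$, and obtain an escape function with bounds that are uniform in time. We apply this construction to particle paths. The exponential of the escape function is a weight that overcomes vortex stretching. We also use it to define a weighted Helmholtz decomposition, which removes the pressure from the weighted energy identity exactly. As a result no lower order error is left over, and the topology of $\Omega$ plays no role.

Our main result, Theorem~\ref{main}, stabilizes \eqref{euler} globally whenever $\omega$ meets every component of $\pa\Omega$, a condition that is also necessary. Its first part gives a Lipschitz law with two auxiliary scalar variables. This law keeps solutions smooth even in the presence of an arbitrary additional smooth force. The second part gives a stationary law $f=F(u)$, which is locally Lipschitz outside a subspace of codimension two. The third part removes that exceptional subspace when a steady flow of the kind used in \cite{Cor99,Gla05} is available.

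\section{Preliminaries and Setup}

\subsection{The Controlled Euler Equations}

Throughout, $\Omega$ is either a bounded connected open subset of $\R^3$ with smooth boundary, or the torus $\T^3$, in which case statements about $\pa\Omega$ are void. The control region $\omega$ is a nonempty, relatively open subset of $\Ob$. We fix an integer $s\ge4$, write $\|\cdot\|_k$ for the $H^k(\Omega)$ norm, and set
\[
X^k=\{u\in H^k(\Omega;\R^3):\ \dive u=0,\ u\cdot\nu|_{\pa\Omega}=0\}.
\]
The Leray projector $\PP$ is the orthogonal projection of $L^2$ onto $X^0$. Its kernel consists of the gradients, and it is bounded on each $H^k$. Equation \eqref{euler} is equivalent to
\begin{equation}\label{rot}
\pa_tu+\PP(\curl u\times u)=\PP f .
\end{equation}
A \emph{solution} on a time interval $I$ is a function $u\in C(I;X^s)\cap C^1(I;X^{s-1})$ that satisfies \eqref{rot} at every $t\in I$. We write $\Sph=\R/2\pi\mathbb Z$ and $m_\pm=\max(\pm m,0)$.

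\subsection{Standard Estimates}

For $k\ge1$ and $v\in X^k$, the div-curl estimate \cite{BB} and interpolation give
\begin{equation}\label{divcurl}
\|v\|_k^2\approx\|v\|_0^2+\sum_{|\alpha|=k-1}\|\pa^\alpha\curl v\|_0^2 .
\end{equation}
We also use the embedding $H^3\subset C^1(\Ob)$ and the product estimate
\begin{equation}\label{moser}
\|\pa^\alpha w\,\pa^{\alpha'}w'\|_0\lesssim\|w\|_{L^\infty}\|w'\|_j+\|w\|_j\|w'\|_{L^\infty},\qquad j=|\alpha|+|\alpha'| .
\end{equation}

Let $u\in C([0,T];C^1(\Ob))$ be divergence free and tangent to $\pa\Omega$. Suppose that $w:[0,T]\to L^2$ is weakly continuous, and that $(\pa_t+u\cdot\nabla)w=R\in L^\infty L^2$ in the sense of distributions. Composition with the volume preserving flow of $u$ shows that $w\in C([0,T];L^2)$. It also shows that, for every $C^1$ weight $W$,
\begin{equation}\label{transport}
\frac12\frac d{dt}\int W|w|^2=\frac12\int(\pa_tW+u\cdot\nabla W)|w|^2+\int W\,w\cdot R .
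\end{equation}

Finally, we recall the local theory for a prescribed force \cite{Tem,KL}. There is a constant $C_E\ge1$ with the following property. For all $R,R'>0$ there is $T>0$ such that, if $u_0\in X^s$ and $f\in C([0,T];H^s)$ satisfy $\|u_0\|_s\le R$ and $\sup\|f\|_s\le R'$, then \eqref{rot} has a solution on $[0,T]$ with $u(0)=u_0$ and $\sup\|u\|_s\le C_ER$. Moreover, two solutions $u,u'$ with the same initial value and with forces $f,f'$ satisfy
\begin{equation}\label{diff}
\|(u-u')(t)\|_{s-1}\le C\int_0^t\|\PP(f-f')\|_{s-1}\,dt',
\end{equation}
where $C$ depends only on upper bounds for $t$ and for the $X^s$ norms of the solutions. This follows by estimating $u-u'$ in $L^2$ and its curl in $H^{s-2}$.

\subsection{The Geometric Conditions}

Our basic hypothesis is the following.

\begin{assumption}\label{A1}
The set $\omega$ meets every connected component of $\pa\Omega$.
\end{assumption}

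On the torus this is no restriction. If $\pa\Omega$ is connected, then $\omega$ may be an arbitrarily small neighborhood of one boundary point. The last part of the theorem uses one more hypothesis.

\begin{assumption}\label{A2}
There is $h\in C^\infty(\Ob;\R^3)$, supported in $\omega$, such that $\PP h$ has no zero in $\Ob\setminus\omega$.
\end{assumption}

Outside $\omega$ the field $\PP h$ is the gradient of a harmonic function. Thus Assumption~\ref{A2} asks for a steady potential flow with no uncontrolled stagnation point. It holds for a slab $\{|x_1|<\epsilon\}$ in $\T^3$, with $h=\chi(x_1)e_1$. In every $\Omega$, the two assumptions hold for control regions of arbitrarily small volume; see the end of Section~\ref{sec:potential}.

\subsection{The Main Result}

\begin{theorem}\label{main}
Suppose that Assumption~\ref{A1} holds.
\begin{enumerate}[label=(\roman*)]
\item There is a map $(\F,\mu):X^s\times\R\times\Sph\to H^s\times\R$, Lipschitz on bounded sets and with $\F$ supported in $\omega$, that has the following property. For all $(u_0,m_0,\tau_0)\in X^s\times\R\times\Sph$ and all $g\in C([0,\infty);H^s)$, the system
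\begin{equation}\label{loop}
\pa_tu+\PP(\curl u\times u)=\PP\big(\F(u,m,\tau)+g\big),\qquad \dot m=\mu(u,m,\tau),\qquad\dot\tau=m
\end{equation}
has a unique global solution with these initial values. With $\rho_0=|m_0|+\|u_0\|_{s-1}$, it satisfies
\begin{equation}\label{decay}
|m(t)|+\|u(t)\|_{s-1}\lesssim\frac{\rho_0}{1+t\rho_0}+\sup_{[0,t]}\|g\|_{s-1}^{1/2}.
\end{equation}
If $g=0$, then also
\begin{equation}\label{topdecay}
\|u(t)\|_s\lesssim(|m_0|+\|u_0\|_s)(1+t\rho_0)^{-c}.
\end{equation}

\item There is a map $F:X^s\to H^s$, with $F(u)$ supported in $\omega$ and $\|F(u)\|_s\lesssim\|u\|_{s-1}\|u\|_s$, such that for every $u_0\in X^s$ the equation \eqref{rot} with $f=F(u)$ has a unique global solution. It satisfies
\begin{equation}\label{static}
\|u(t)\|_{s-1}\lesssim\frac{\|u_0\|_{s-1}}{1+t\|u_0\|_{s-1}},\qquad
\|u(t)\|_s\lesssim\frac{\|u_0\|_s}{(1+t\|u_0\|_{s-1})^{c}} .
\end{equation}
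The map $F$ is locally Lipschitz outside a closed subspace of codimension two, which no nonzero solution meets at a positive time.

\item If Assumption~\ref{A2} also holds, then there is a map $F$ that is Lipschitz on every bounded subset of $X^s$ and has the properties in the first two sentences of \textup{(ii)}.
\end{enumerate}
The exponent $c>0$ and the implicit constants depend only on $\Omega$, $\omega$ and $s$.
\end{theorem}

Both the hypothesis and the rate $1/t$ are sharp.

\begin{proposition}\label{sharp}
Consider solutions of \eqref{rot} whose force vanishes outside $\omega$.
\begin{enumerate}[label=(\roman*)]
\item If Assumption~\ref{A1} fails, then there are arbitrarily small smooth data for which no solution tends to zero in $C^1(\Ob)$.
\item If $\overline\omega\ne\Ob$, then there is a smooth $u_*\in X^s$ with the following property. For each $C'$ there is $c'>0$ such that every global solution with $u(0)=\epsilon u_*$, $\epsilon>0$, and $\sup_t\|u\|_{s-1}\le C'\epsilon$ satisfies $\|u(t)\|_{s-1}\ge c'\epsilon$ for $0\le t\le c'/\epsilon$.
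\end{enumerate}
\end{proposition}

Theorem~\ref{main} is a three-dimensional counterpart of \cite{Cor99,Gla05}, under the same condition on the boundary components. It differs from those results in two respects. Our control is a force, which may be confined to a thin layer along small pieces of the wall; we do not construct a law that acts through boundary values alone. Also, without Assumption~\ref{A2} we obtain either a Lipschitz law with auxiliary variables or a stationary law with a discontinuity, and we do not obtain both advantages at once.

Besides \cite{AT}, the proof draws on several earlier ideas. Following a fast potential flow, with an amplitude proportional to the size of the perturbation, is Coron's strategy \cite{Cor96,Cor99}. Proposition~\ref{flush} is a version for interior forces of the flushing lemmas in \cite{Cor96,Gla00}. Working with the velocity modulo gradients comes from the impulse formulation \cite{Ose}. Weighted time averages also appear in Gramian feedback laws \cite{Kom} and in the construction of strict Lyapunov functions \cite{MM}; see \cite{Cor26} for recent work on such functions for damped waves.

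\section{The Escape Function}

The force can set the whole fluid in motion at once, but only through the pressure. The flows that it creates instantly are the fields $\PP h$ with $h$ supported in $\omega$. In this section we find a periodic family of such flows that sweeps every particle through $\omega$, and we construct an escape function for it.

\subsection{Rescaling}

Let $U=U(\tau,x)$ be the periodic family. We will write
\[
u=mU(\tau)+v,\qquad \dot\tau=m .
\]
Measured in the time $\tau$, the perturbation $v$ is carried by $U+v/m$. If $m$ is kept much larger than $v$, then the geometry of the problem is that of the fixed vector field
\[
\D=\pa_\tau+U\cdot\nabla\qquad\text{on }\Sph\times\Ob,
\]
whatever the size of the data.

\subsection{The Main Lemma}

Fix an open ball $B$ with $\overline B\subset\omega\cap\Omega$. Choose divergence free fields $\Psi_1,\Psi_2\in C_c^\infty(B;\R^3)$ that are orthonormal in $L^2$, and put
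\[
\ell_j(w)=\int w\cdot\Psi_j,\qquad \Pi w=\ell_1(w)\Psi_1+\ell_2(w)\Psi_2 .
\]
Note that $\ell_j(\PP w)=\ell_j(\Pi w)=\ell_j(w)$. For the stationary laws, these two functionals will store $m$ and $\tau$ in the fluid itself.

\begin{lemma}\label{mainlemma}
Under Assumption~\ref{A1} there exist a constant $C_0$ and smooth functions
\[
a:\Ob\to[0,1],\qquad h:\Sph\times\Ob\to\R^3,\qquad q:\Sph\times\Ob\to\R
\]
such that $a$ and $h$ are supported in $\omega$, $a=1$ on $B$, and, with $U=\PP h$,
\begin{equation}\label{escape}
\D q+C_0a\ge1,
\end{equation}
\begin{equation}\label{normal}
\ell_1(U(\tau))+i\ell_2(U(\tau))=e^{i\tau}.
\end{equation}
Under Assumption~\ref{A2} the same holds with $h$ and $q$ independent of $\tau$, and with \eqref{normal} replaced by $\ell_1(U)=1$.
\end{lemma}

The proof has two steps.
\begin{description}
\item[Section~\ref{sec:potential}] We show that forces supported in $B$ can move every particle into $\{a>0\}$ within a fixed time.
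\item[Section~\ref{sec:pfmain}] We deduce a uniform geometric control condition and average $a$ along the flow.
\end{description}

\subsection{Results on Potential Flows}\label{sec:potential}

Let $\mathcal V=\{\PP h:h\in C_c^\infty(B;\R^3)\}$. Its elements are smooth on $\Ob$ and tangent to the boundary. We call $\Omega$ and the components of $\pa\Omega$ the \emph{strata} of $\Ob$.

\begin{lemma}\label{span}
For $x\in\Ob\setminus\overline B$, the space $\{Y(x):Y\in\mathcal V\}$ is the tangent space at $x$ of the stratum containing $x$.
\end{lemma}

\begin{proof}
Otherwise there is a tangent vector $e\neq0$ with $e\cdot Y(x)=0$ for all $Y\in\mathcal V$. By $L^4$ regularity for the Neumann problem and the embedding $W^{2,4}\subset C^1(\Ob)$, we have $|\nabla\phi(x)|\lesssim\|\Delta\phi\|_{L^4}$ for smooth $\phi$ with $\pa_\nu\phi=0$. Hence there is $w\in L^{4/3}(\Omega)$ such that
\begin{equation}\label{dual}
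\int w\,\Delta\phi=e\cdot\nabla\phi(x)\qquad\text{for all }\phi\in C^\infty(\Ob)\text{ with }\pa_\nu\phi=0 .
\end{equation}
In particular, $w$ is harmonic in the connected set $\Omega\setminus\{x\}$.

For $h\in C_c^\infty(B;\R^3)$ we have $\PP h=h-\nabla\phi$, where $\Delta\phi=\dive h$ and $\pa_\nu\phi=0$. Since $h(x)=0$, \eqref{dual} gives $\int w\dive h=-e\cdot\PP h(x)=0$. Thus $w$ is constant in $B$, and by analyticity it is constant in $\Omega\setminus\{x\}$. The left side of \eqref{dual} therefore vanishes for every admissible $\phi$. This is impossible, because $e$ is tangent to the stratum and the Neumann condition does not constrain tangential derivatives.
\end{proof}

\begin{proposition}\label{flush}
Let $O\subset\Ob$ be a relatively open set that contains $\overline B$ and meets every component of $\pa\Omega$. There is a smooth field $h$ on $\Sph\times\Ob$, supported in $\Sph\times B$, such that every trajectory of $\pa_\tau+\PP h\cdot\nabla$ meets $\Sph\times O$ within time $4\pi$.
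\end{proposition}

\begin{proof}
Let $\mathcal G$ be the group of diffeomorphisms of $\Ob$ generated by the flows $e^{rY}$ with $r\in\R$ and $Y\in\mathcal V$. The set $S=\bigcup_{\Phi\in\mathcal G}\Phi^{-1}(O)$ is open, is invariant under $\mathcal G$, and meets every stratum.

Suppose that $x\notin S$, so that $x\notin\overline B$. By Lemma~\ref{span} there are $Y_1,\dots,Y_d\in\mathcal V$ whose values at $x$ form a basis of the tangent space of the stratum. The inverse function theorem, applied to
\[
(r_1,\dots,r_d)\mapsto e^{r_1Y_1}\cdots e^{r_dY_d}x,
\]
shows that the orbit of $x$ contains a neighborhood of $x$ in that stratum. This orbit does not meet $S$. Hence $S$ is both open and closed in each stratum, and so $S=\Ob$.

By compactness there are $\Phi_1,\dots,\Phi_l\in\mathcal G$ with $\Ob=\bigcup_j\Phi_j^{-1}(O)$. Write each of the maps $\Phi_1,\Phi_1^{-1},\dots,\Phi_l,\Phi_l^{-1}$ as a product of flows. A factor $e^{rY}$ is generated by the field $\chi(\tau)Y$, for any test function $\chi$ with integral $r$. Choose these test functions with consecutive disjoint supports in $(0,2\pi)$, and add the resulting fields. The sum has the form $\PP h(\tau)$, with $h$ supported in $B$.

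A trajectory that starts at $(0,x)$ visits each of the points $\Phi_j(x)$ within time $2\pi$, and one of them lies in $O$. An arbitrary trajectory reaches the phase $0\in\Sph$ within time $2\pi$.
\end{proof}

Lemma~\ref{span} also provides the examples announced after Assumption~\ref{A2}. For any small ball $B$, take $Y\in\mathcal V$ that does not vanish identically on $\Omega\setminus\overline B$. It is analytic there, so its zero set in $\Ob\setminus\overline B$ has measure zero. Every neighborhood of the union of $\overline B$, this zero set, and one point of each boundary component satisfies both assumptions.

\subsection{Proof of the Main Lemma}\label{sec:pfmain}

We first find $a$, $h$ and $L$ such that
\begin{equation}\label{meet}
\text{every trajectory of $\D$ meets $\{a>0\}$ within time $L$.}
\end{equation}
Under Assumption~\ref{A1}, choose a smooth $a:\Ob\to[0,1]$ that is supported in $\omega$, and equals $1$ on $\overline B$ and at one point of each boundary component. Then apply Proposition~\ref{flush} with $O=\{a>0\}$.

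Under Assumption~\ref{A2}, use the given $h$. Choose $a$ supported in $\omega$ and equal to $1$ on $\overline B$, on the support of $h$, and on the zero set of $\PP h$. Write $\PP h=h+\nabla\theta$. On the compact set $\{a=0\}$ we have $U\cdot\nabla\theta=|U|^2\ge c_0>0$. Since $\theta$ is bounded, \eqref{meet} follows.

Next we add to $h(\tau)$ a linear combination of $\Psi_1$ and $\Psi_2$, with coefficients smooth in $\tau$, so that \eqref{normal} holds. In the steady case we add a constant multiple of $\Psi_1$, so that $\ell_1(U)=1$. Since $\PP\Psi_j=\Psi_j$, this changes $U$ only inside $B$, where $a=1$. A trajectory that avoids $\{a>0\}$ is unaffected, so \eqref{meet} still holds.

Let $\varphi_r$ be the flow of $\D$. By \eqref{meet} and the compactness of $\Sph\times\Ob$, there is $\delta>0$ such that
\[
\int_0^La\circ\varphi_r\,dr\ge\delta\qquad\text{on }\Sph\times\Ob .
\]
This is the analogue for particle paths of the geometric control condition in \cite{AT}. We use the forward half of the symbol from \cite[Section 3.4]{AT}, namely
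\[
q=\frac1\delta\int_0^L(L-r)\,a\circ\varphi_r\,dr .
\]
The function $q$ is smooth up to the boundary, and it is independent of $\tau$ if $U$ is. Since $\D(a\circ\varphi_r)=\pa_r(a\circ\varphi_r)$, an integration by parts gives
\[
\D q=\frac1\delta\int_0^La\circ\varphi_r\,dr-\frac L\delta a\ \ge\ 1-\frac L\delta a .
\]
This is \eqref{escape} with $C_0=L/\delta$. \qed

\section{The Weighted Energy Estimate}

From now on $a$, $h$, $U$ and $q$ are those of Lemma~\ref{mainlemma}, in either of its two forms. The feedback law has five positive parameters. We fix $\sigma$, $\gamma$ and $A$ in this section, and $M$ and $K$ in the next.

\subsection{Weighted Norms}

We use one weight for each sign of $m$:
\[
W_\pm=e^{\mp2\sigma q}.
\]
By \eqref{escape},
\begin{equation}\label{weight}
\tfrac12\,m\,\D W_\pm=-\sigma|m|(\D q)W_\pm\le-\sigma|m|(1-C_0a)W_\pm\qquad\text{if }\pm m\ge0 .
\end{equation}

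Given $\tau\in\Sph$ and $v\in X^0$, define $\beta_\pm=v+\nabla\phi_\pm$ by solving the Neumann problem
\begin{equation}\label{gauge}
\dive\big(W_\pm(\tau)(v+\nabla\phi_\pm)\big)=0,\qquad\pa_\nu\phi_\pm=0 .
\end{equation}
Equivalently, $\beta_\pm$ minimizes $\int W_\pm|\beta|^2$ among all fields that differ from $v$ by a gradient. By elliptic regularity, the linear map $v\mapsto\beta_\pm$ is bounded from $X^k$ to $H^k$ for each $k\ge0$, and it depends smoothly on $\tau$. We have
\begin{equation}\label{beta}
W_\pm\beta_\pm\in X^0,\qquad\PP\beta_\pm=v,\qquad\curl\beta_\pm=\curl v,\qquad\|\beta_\pm\|_0\approx\|v\|_0 .
\end{equation}
For $k\in\{s-1,s\}$, set
\[
I^\pm=\int W_\pm|\beta_\pm|^2,\qquad J_k^\pm=\sum_{|\alpha|=k-1}\int W_\pm|\pa^\alpha\curl v|^2,\qquad N_k^\pm=(J_k^\pm+AI^\pm)^{1/2}.
\]
By \eqref{divcurl}, each $N_k^\pm$ is a norm equivalent to $\|v\|_k$, uniformly in $\tau$. We abbreviate $N=N_{s-1}^+$.

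\subsection{The Feedback Law}

For $(u,m,\tau)\in X^{s-1}\times\R\times\Sph$, put
\[
v=u-mU(\tau),\qquad n=MN,\qquad b=m_+\beta_++m_-\beta_-,
\]
and define
\begin{align}
\mu&=K(n+|m|)(n-m),\label{mu}\\
\F&=\mu h+m^2\pa_\tau h+m\curl h\times u-\gamma ab+\Pi(\curl v\times u).\label{F}
\end{align}
The first three terms of $\F$ sustain the flow $mU(\tau)$, and the fourth is the damping. The last term is needed only for the stationary laws. All five are supported in $\omega$.

For $k\in\{s-1,s\}$, the map $(\F,\mu):X^k\times\R\times\Sph\to H^k\times\R$ is Lipschitz on bounded sets. Indeed, $N$ is a norm in $v$ with $|\pa_\tau N|\lesssim N$, and the only derivative of $v$ in \eqref{F} occurs under the finite rank operator $\Pi$. Moreover,
\begin{equation}\label{Fbound}
\|\F\|_k\lesssim(|m|+\|u\|_{s-1})(|m|+\|u\|_k).
\end{equation}

Along a solution of \eqref{loop} we have $\pa_t(mU)=\PP(\mu h+m^2\pa_\tau h)$ and $\curl u=m\curl h+\curl v$. Therefore
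\begin{equation}\label{veq}
\pa_tv+\PP(\curl v\times u+\gamma ab)=\Pi(\curl v\times u)+\PP g .
\end{equation}
The function $\mu$ does not appear in \eqref{veq}, so the amplitude $m$ can be changed as quickly as we wish.

\subsection{The Estimate}

\begin{proposition}\label{energy}
There are $\sigma,\gamma,A$ and $C_*\ge1$, independent of $M$ and $K$, with the following property. Along any solution of \eqref{loop}, and for $k\in\{s-1,s\}$, the functions $N_k^\pm$ are locally Lipschitz in time and satisfy almost everywhere
\begin{align}
|\dot N_k^\pm|&\le C_*(|m|+N)N_k^\pm+C_*\|g\|_k,\label{crude}\\
\dot N_k^\pm&\le(-|m|+C_*N)N_k^\pm+C_*\|g\|_k\qquad\text{when }\pm m\ge0 .\label{good}
\end{align}
\end{proposition}

\begin{proof}
Fix a sign and drop it from $W$, $\beta$, $I$ and $J_k$. Let $\zeta=\curl v$. For $|\alpha|=k-1$, put
\[
T_\alpha=\pa^\alpha\zeta\cdot\nabla U-\sum_i\alpha_i\,\pa_iU\cdot\nabla\pa^{\alpha-e_i}\zeta .
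\]
There is $\Lambda$, depending only on $U$ and $s$, such that pointwise
\begin{equation}\label{Lambda}
|\nabla U|\le\Lambda,\qquad\sum_{|\alpha|=k-1}|T_\alpha|^2\le\Lambda^2\sum_{|\alpha|=k-1}|\pa^\alpha\zeta|^2 .
\end{equation}
We take $\sigma=\Lambda+2$. Because the bounds \eqref{Lambda} are pointwise, they hold with the same constant in every weighted $L^2$ space.

\smallskip
\emph{The velocity.} We pair \eqref{veq} with $W\beta$. By \eqref{beta}, this field is orthogonal to gradients. We may therefore drop $\PP$, and replace $\pa_tv$ by $\pa_t\beta$. We also use
\[
\curl v\times u=\curl\beta\times u=u\cdot\nabla\beta+\sum_j\beta_j\nabla u_j-\nabla(u\cdot\beta)
\]
and $(\pa_t+u\cdot\nabla)W=m\D W+v\cdot\nabla W$. An integration by parts gives
\begin{equation}\label{Idot}
\begin{split}
\tfrac12\dot I={}&\tfrac12\int(m\D W+v\cdot\nabla W)|\beta|^2-\sum_{i,j}\int W\beta_i\beta_j\,\pa_iu_j\\
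&-\gamma\int aW\beta\cdot b+\int W\beta\cdot\big(\Pi(\curl v\times u)+g\big).
\end{split}
\end{equation}
The term containing $\Pi$ involves only the values of $\beta$ in $B$. Indeed,
\begin{equation}\label{ell}
|\ell_j(\curl v\times u)|=\Big|\int\beta\cdot\curl(u\times\Psi_j)\Big|\lesssim(|m|+\|v\|_{C^1})\|\beta\|_{L^2(B)} .
\end{equation}
Since $a=1$ on $B$, it follows that
\[
\Big|\int W\beta\cdot\Pi(\curl v\times u)\Big|\le C_1(|m|+\|v\|_{C^1})\int aW|\beta|^2,
\]
where $C_1$ depends on $\sigma$ but not on $\gamma$. We take $\gamma=\sigma C_0+C_1$. If $\pm m\ge0$, then $b=|m|\beta$, and \eqref{weight}, \eqref{Lambda} and \eqref{Idot} yield
\begin{equation}\label{low}
\tfrac12\dot I\le-2|m|I+C\|v\|_{C^1}I+C\|g\|_0I^{1/2}.
\end{equation}

\smallskip
\emph{The vorticity.} Since $\curl b=|m|\zeta$, the curl of \eqref{veq} is
\[
(\pa_t+u\cdot\nabla+\gamma|m|a)\zeta=\zeta\cdot\nabla u-\gamma\nabla a\times b+\curl\Pi(\curl v\times u)+\curl g .
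\]
We apply $\pa^\alpha$ with $|\alpha|=k-1$ and substitute $u=mU+v$. This gives
\[
(\pa_t+u\cdot\nabla+\gamma|m|a)\pa^\alpha\zeta=mT_\alpha+R_\alpha,
\]
where
\begin{equation}\label{R}
\|R_\alpha\|_0\lesssim|m|\|v\|_{k-1}+\|v\|_{C^1}\|v\|_k+\|g\|_k .
\end{equation}
To check \eqref{R}, note that the terms with $mU$ that are not in $mT_\alpha$ contain at most $k-2$ derivatives of $\zeta$. So does the commutator $|m|[\pa^\alpha,a]\zeta$. Next, $\|b\|_{k-1}\lesssim|m|\|v\|_{k-1}$, and the term with $\Pi$ is controlled by \eqref{ell}. Finally, $[\pa^\alpha,v\cdot\nabla]\zeta$ and $\pa^\alpha(\zeta\cdot\nabla v)$ are sums of products of two derivatives of $\nabla v$, of total order $k-1$. They are controlled by \eqref{moser}.

By \eqref{transport},
\begin{equation}\label{Jdot}
\begin{split}
\tfrac12\dot J_k={}&\sum_\alpha\int\big(\tfrac12m\D W+\tfrac12v\cdot\nabla W-\gamma|m|aW\big)|\pa^\alpha\zeta|^2\\
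&+\sum_\alpha\int W\pa^\alpha\zeta\cdot(mT_\alpha+R_\alpha).
\end{split}
\end{equation}
If $\pm m\ge0$, then \eqref{weight}, \eqref{Lambda} and \eqref{R} give
\begin{equation}\label{high}
\tfrac12\dot J_k\le-2|m|J_k+C_2|m|\|v\|_{k-1}\|v\|_k+C\big(\|v\|_{C^1}\|v\|_k+\|g\|_k\big)\|v\|_k .
\end{equation}

\smallskip
\emph{Conclusion.} By interpolation and \eqref{divcurl}, we can fix $A\ge1$ so that
\[
C_2\|v\|_{k-1}\|v\|_k\le J_k+AI
\]
for both signs and both values of $k$. Add $A$ times \eqref{low} to \eqref{high}, and use $\|v\|_{C^1}\lesssim N$. For $\pm m\ge0$ we obtain
\[
\tfrac12\tfrac d{dt}(N_k^\pm)^2\le(-|m|+C_*N)(N_k^\pm)^2+C_*\|g\|_kN_k^\pm .
\]
For either sign of $m$, estimating each term of \eqref{Idot} and \eqref{Jdot} in absolute value gives
\[
\big|\tfrac12\tfrac d{dt}(N_k^\pm)^2\big|\le C_*(|m|+N)(N_k^\pm)^2+C_*\|g\|_kN_k^\pm,
\]
after increasing $C_*$. The last bound shows that $N_k^\pm$ is locally Lipschitz. Its derivative then vanishes almost everywhere on its zero set. Elsewhere we divide by $N_k^\pm$ to obtain \eqref{crude} and \eqref{good}.
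\end{proof}

\section{Global Decay}

We now fix the remaining parameters:
\[
M=4C_*,\qquad K=4C_*+1 .
\]
In particular $C_*N=n/4$. We write $\rho=n+|m|$, so that $\rho\approx|m|+\|u\|_{s-1}$.

\subsection{Local Existence}

\begin{lemma}\label{local}
System \eqref{loop} has a unique maximal solution. If its life span is finite, then $|m|+\|u\|_s$ is unbounded.
\end{lemma}

\begin{proof}
Let $|m_0|+\|u_0\|_s\le R$. Starting from the constant triple $(u_0,m_0,\tau_0)$, let $u^{j+1}$ solve \eqref{rot} with initial value $u_0$ and force $\F(u^j,m^j,\tau^j)+g$, and put
\[
m^{j+1}=m_0+\int_0^t\mu(u^j,m^j,\tau^j)\,dt',\qquad\tau^{j+1}=\tau_0+\int_0^tm^j\,dt' .
\]
By \eqref{Fbound} and the local theory, the bounds $\|u^j\|_s\le C_ER$ and $|m^j|\le2R$ propagate on an interval $[0,T]$. Here $T$ depends only on $R$ and on $\sup_{[0,1]}\|g\|_s$. After decreasing $T$, the iteration contracts in $C([0,T];X^{s-1}\times\R^2)$, by \eqref{diff} and the Lipschitz property of $(\F,\mu)$ on $X^{s-1}$.

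The limit solves \eqref{loop}, and $u$ is bounded and weakly continuous in $X^s$. By \eqref{moser}, the derivatives of order $s-1$ of $\curl u$ solve transport equations with sources in $L^\infty L^2$. They are therefore continuous in $L^2$. Thus $u\in C([0,T];X^s)$ by \eqref{divcurl}, and the equation gives $u\in C^1([0,T];X^{s-1})$. Uniqueness follows from \eqref{diff} and Gronwall's inequality. The continuation criterion follows from the dependence of $T$ on $R$.
\end{proof}

\subsection{Decay with Auxiliary Variables}

We prove Theorem~\ref{main}(i). Work on a compact interval $[0,T]$ on which the solution exists, and let $\Gamma=MC_*\sup_{[0,T]}\|g\|_{s-1}$. All differential inequalities below hold almost everywhere.

Apply Proposition~\ref{energy} to $N^+_{s-1}$, using \eqref{good} when $m\ge0$ and \eqref{crude} when $m<0$. This gives
\[
\dot n\le\big(-m_++C_*m_-+\tfrac14n\big)n+\Gamma .
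\]
Let $\kappa=(n-m)_+$ be the amount by which the amplitude falls short of $n$. Then $m_+\ge n-\kappa$ and $m_-\le\kappa\le\rho$. Together with \eqref{mu}, this yields
\begin{align*}
\dot n&\le-\tfrac34n^2+2C_*n\kappa+\Gamma,\\
\dot\kappa&\le2C_*n\kappa-K\rho\kappa+\Gamma,\\
\tfrac d{dt}m_+&\le K(n^2-m_+^2).
\end{align*}
For the last two lines we used that $\kappa$ and $m_+$ have zero derivative almost everywhere on their zero sets. Define
\[
\Ly=n+\kappa+\frac{m_+}{2K}\approx\rho .
\]
Since $K\rho\kappa\ge4C_*n\kappa+\kappa^2$, we find that
\[
\dot\Ly\le-\tfrac14n^2-\kappa^2-\tfrac12m_+^2+2\Gamma\le-\tfrac1{12}\Ly^2+2\Gamma .
\]
The function
\[
\frac{\Ly(0)}{1+t\Ly(0)/12}+\sqrt{24\Gamma}
\]
is a supersolution of this inequality, so it bounds $\Ly$ on $[0,T]$. This proves \eqref{decay}. By \eqref{crude} with $k=s$ and Gronwall's inequality, $\|u\|_s$ remains bounded on bounded time intervals. The solution is therefore global, by Lemma~\ref{local}.

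It remains to prove \eqref{topdecay}, so let $g=0$. In view of \eqref{decay}, it is enough to estimate $\|v\|_s$. We have $\mu\ge0$ whenever $m\le0$, so once $m$ is nonnegative it remains so. We apply \eqref{good} on the at most two intervals on which $m<0$ or $m\ge0$. Since $N_s^+\approx N_s^-$, we obtain
\begin{equation}\label{top}
\|v(t)\|_s\lesssim\|v(0)\|_s\exp\int_0^t\big(-|m|+\tfrac14n\big)\,dt' .
\end{equation}

We may assume that $v(0)\neq0$. By \eqref{crude} we have $|\dot n|\le C_*\rho n$, so $n>0$ at all times. Let $y=m/n$. On the set $E=\{t:|y(t)|<\frac12\}$,
\[
\dot y=Kn(1+|y|)(1-y)-y\frac{\dot n}n\ge\Big(\frac K2-\frac34C_*\Big)n\ge n .
\]
The truncation $\max(-\frac12,\min(y,\frac12))$ has derivative $\dot y\mathbf 1_E$, and it varies in an interval of length one. Hence $\int_En\,dt\le1$. On the other hand,
\[
-|m|+\tfrac14n\le-\tfrac16\rho+n\mathbf 1_E .
\]
Finally, $|\dot\rho|\le(K+C_*)\rho^2$, which implies
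\[
\int_0^t\rho\,dt'\ge\frac{\log(1+t\rho(0))}{K+C_*} .
\]
Inserting these three bounds in \eqref{top} gives \eqref{topdecay} with $c=1/(6K+6C_*)$. \qed

\subsection{Decay with Stationary Feedback}

We now prove parts (ii) and (iii), and so we take $g=0$. Since $a=1$ on $B$ and $\ell_j$ vanishes on gradients, we have $\ell_j(ab)=|m|\ell_j(v)$. Hence, for every triple $(u,m,\tau)$,
\begin{equation}\label{modes}
\ell_j(\F-\curl u\times u)=\mu\,\ell_j(U)+m^2\ell_j(\pa_\tau U)-\gamma|m|\ell_j(v).
\end{equation}
Along a solution of \eqref{loop}, it follows that
\begin{equation}\label{invariant}
\tfrac d{dt}\ell_j(v)=-\gamma|m|\ell_j(v).
\end{equation}
Each condition $\ell_j(v)=0$ is therefore preserved in time.

\begin{proof}[Proof of Theorem~\ref{main}(iii)]
We use the steady form of Lemma~\ref{mainlemma}. Then $\F$ and $\mu$ do not depend on $\tau$, and $\ell_1(U)=1$. Define
\[
F(u)=\F(u,\ell_1(u),0).
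\]
This map is Lipschitz on bounded sets, and \eqref{Fbound} gives the stated bound on $F$.

Solve \eqref{loop} with $m_0=\ell_1(u_0)$. By \eqref{invariant} we have $m=\ell_1(u)$ at all times, so $u$ solves \eqref{rot} with $f=F(u)$. Since $\rho_0\approx\|u_0\|_{s-1}$, the estimates \eqref{static} follow from part (i).

Conversely, let $u$ solve \eqref{rot} with $f=F(u)$, and put $m=\ell_1(u)$. Then $\ell_1(v)=0$, and \eqref{modes} gives $\dot m=\mu$. Thus $(u,m,\int_0^tm)$ solves \eqref{loop}, which proves uniqueness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(ii)]
We use the periodic form of Lemma~\ref{mainlemma}. Let $z(u)=\ell_1(u)+i\ell_2(u)$, and define
\[
F(u)=\F\big(u,|z(u)|,\arg z(u)\big),\qquad\text{with the convention }\arg0=0 .
\]
This map is locally Lipschitz outside the subspace $\{z=0\}$, which has codimension two. By \eqref{Fbound}, $\|F(u)\|_k\lesssim\|u\|_{s-1}\|u\|_k$ for $k\in\{s-1,s\}$. If $u_0=0$, then this bound and \eqref{diff} show that $u=0$ is the only solution. We assume from now on that $u_0\ne0$.

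\smallskip
\emph{Existence.} Solve \eqref{loop} with $m_0=|z(u_0)|$ and $\tau_0=\arg z(u_0)$. By \eqref{normal} we have $\Pi v(0)=0$. Then \eqref{invariant} gives $z(u)=me^{i\tau}$ at all times. While $m\ge0$,
\begin{equation}\label{mlower}
\dot m=K(n^2-m^2)\ge-Km^2 .
\end{equation}
If $m_0=0$, then $v(0)=u_0\ne0$, and so $\dot m(0)>0$. In every case, therefore, $m(t)>0$ for $t>0$. It follows that $(m,\tau)=(|z(u)|,\arg z(u))$ for all $t\ge0$. Thus $u$ solves \eqref{rot} with $f=F(u)$, and $z(u(t))\neq0$ for $t>0$. The estimates \eqref{static} again follow from part (i).

\smallskip
\emph{Uniqueness.} Let $u$ be any solution with $f=F(u)$, and put $z=z(u)$, $m=|z|$ and $\tau=\arg z$. Then $z$ is $C^1$ in time and $\Pi v=0$. By \eqref{normal} and \eqref{modes},
\[
\dot z=(\mu+im^2)e^{i\tau}
\]
at every time. On any interval where $z\ne0$, this says that $\dot m=\mu$ and $\dot\tau=m$. By \eqref{mlower}, $z$ cannot return to zero once it is nonzero.

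If $z(0)\neq0$, it follows that $(u,m,\tau)$ solves \eqref{loop}. If $z(0)=0$, then $\dot z(0)=Kn(0)^2$ is a positive real number. Hence $z(t)\ne0$ for $t>0$, and $\tau(t)\to0=\tau(0)$ as $t\to0$. So $(u,m,\tau)$ is continuous at $t=0$, and it solves \eqref{loop} in this case too. By Lemma~\ref{local}, $u$ is the solution constructed above.
\end{proof}

\subsection{Sharpness}

\begin{proof}[Proof of Proposition~\ref{sharp}]
(i) Let $\Sigma$ be a component of $\pa\Omega$ that does not meet $\omega$. The flow of $u$ preserves $\Sigma$, and $f=0$ on $\Sigma$. By Kelvin's theorem, the circulation of $u$ around every loop in $\Sigma$ that moves with the fluid is constant. The two-form $(\curl u\cdot\nu)\,dS$ on $\Sigma$ is therefore transported by the flow, and
\[
\int_\Sigma|\curl u\cdot\nu|\,dS
\]
is conserved. It is positive for $u_0=\epsilon\PP w$, where $\epsilon>0$ and $w$ is any smooth field such that $\curl w\cdot\nu$ does not vanish identically on $\Sigma$. For such data $\|u(t)\|_{C^1}$ is bounded below.

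(ii) Choose $x_0\in\Omega\setminus\overline\omega$, and a divergence free $u_*\in C_c^\infty(\Omega;\R^3)$ with $|\curl u_*(x_0)|=1$. By hypothesis, $\|u\|_{C^1}\lesssim C'\epsilon$. If $c'$ is small, then for $t\le c'/\epsilon$ the particle issued from $x_0$ stays outside $\overline\omega$, and $\int_0^t\|\nabla u\|_{L^\infty}\,dt'\le1$. Along its path we have $\frac d{dt}\curl u=\curl u\cdot\nabla u$. Hence $\|\curl u(t)\|_{L^\infty}\ge\epsilon/e$. The claim follows from Sobolev embedding, after decreasing $c'$.
\end{proof}

\end{document}
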